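\documentclass[a4paper,12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\MC}{\mathrm{MC}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title{Orbit Closures for the Braid Group Action\\
on Tuples of Pseudo-Reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the Zariski closures of the infinite orbits of the pure
braid group on irreducible tuples of complex pseudo-reflections, in any
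rank and with any eigenvalues. Such a closure is a union of components
of the relative character variety, unless the tuple is orthogonal or
monomial up to middle convolution. More generally, we classify all
invariant subvarieties of positive dimension, which answers a question
of Litt for these character varieties, apart from finite orbits. The
proof uses twist flows and vanishing cycles of branched covers of the
line.
\end{abstract}

\section{Introduction}

Let $V$ be a finite-dimensional complex vector space. An element
$r\in GL(V)$ is a \emph{pseudo-reflection} if $r-1$ has rank one. It
may have infinite order, and it may be unipotent. Fix $n\ge3$, and
consider tuples
$$
 \rho=(r_1,\ldots,r_n)
$$
of pseudo-reflections acting irreducibly on $V$, up to simultaneous
conjugation. These are the irreducible local systems on the complement
of $n$ points in $\bC$ whose local monodromies are pseudo-reflections,
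with no condition at infinity. The braid group $B_n$ acts on them by
\begin{equation}\label{eq:hurwitz}
 \sigma_i:(\ldots,r_i,r_{i+1},\ldots)\longmapsto
 (\ldots,r_ir_{i+1}r_i^{-1},r_i,\ldots).
\end{equation}
For Picard--Lefschetz transformations, this is the rule for changing a
distinguished basis of vanishing cycles.

If we fix $\dim V$, the determinants $\lambda_i=\det r_i$ and the
conjugacy class of $r_1\cdots r_n$, the irreducible tuples form a smooth
symplectic variety $\cL$, the relative character variety. We call it a
\emph{leaf}. The pure braid group $P_n$ preserves each leaf, and its
action is the non-linear monodromy of the Schlesinger equations. The
case $n=3$ gives the sixth Painlev\'e equation, the case $\dim V=2$ gives
the Garnier systems, and tuples of orthogonal reflections govern
semisimple Frobenius manifolds \cite{Dubrovin}. By the Laplace
transform, the same action describes the Stokes matrices of a linear
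system at a pole of order two with regular semisimple leading term
\cite{BJL}, \cite{Boalch_Klein}. In this form it comes from the
classical limit of the quantum Weyl group action \cite{Boalch_Weyl}.

The following question is raised by Litt \cite{Litt} for mapping class
groups acting on character varieties in general:

\begin{question}\label{q:litt}
Which closed subvarieties of $\cL$ are invariant under $P_n$? In
particular, what are the Zariski closures of the orbits?
\end{question}

We call an irreducible closed subvariety of $\cL$ \emph{periodic} if its
stabilizer has finite index in $P_n$. The periodic subvarieties are
exactly the irreducible components of the invariant ones. Periodic
points correspond to algebraic solutions and have a large literature;
see, e.g., \cite{DM}, \cite{Michel}, \cite{Boalch_Klein}, \cite{LT}.
They are not treated here. In positive dimension, Cantat and Loray
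\cite{CL} showed that there is no periodic curve when $n=3$. In rank
two, orbit closures are described in the announcement of Salehi
Golsefidy and Tamam \cite{GT}, and density in the Deroin--Tholozan
components is proved by Bouilly, Faraco and Maret \cite{BFM}. We know of
no published classification for $n\ge4$ and $\dim V\ge3$.

There are two evident sources of proper periodic subvarieties. The first
is the \emph{orthogonal locus} of a leaf with
$\lambda_1=\cdots=\lambda_n=-1$, which consists of the tuples preserving
a non-degenerate symmetric bilinear form. The second is the following:

\begin{definition}\label{def:monomial}
Let $C\to\bP^1$ be a connected cover of genus $g$ and degree at least
two, unramified away from the $n$ points and $\infty$. Assume that the
fiber over each of the $n$ points either contains a single ramification
point, which is simple, or is unramified and contains a single marked
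point. Consider rank one local systems on the complement in $C$ of the
marked points and the poles, with prescribed local monodromies which are
non-trivial at the marked points. If they exist, they form a torsor $J$
under $H^1(C;\bC^\times)\cong(\bC^\times)^{2g}$, and their direct images
are tuples of pseudo-reflections. The closure of the set of irreducible
ones in their leaf, if non-empty, is a \emph{monomial family} of genus
$g$.
\end{definition}

Both constructions can be followed by the middle convolution $\MC_q$,
$q\in\bC^\times$, which commutes with braids and multiplies each
$\lambda_i$ by $q$. Our result is that nothing else occurs:

\begin{theorem}\label{th:main}
Let $Z$ be a periodic subvariety of positive dimension in a leaf $\cL$.
Then one of the following holds:
\begin{enumerate}
\item $Z$ is a connected component of $\cL$.
\item All the $\lambda_i$ are equal to one number $\lambda$, and
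$\MC_{-1/\lambda}(Z)$ is a connected component of the orthogonal locus
of its leaf.
\item At least three of the $\lambda_i$ are equal to one number
$\lambda$, and $\MC_{-1/\lambda}(Z)$ is a monomial family of genus
$g\ge1$.
\end{enumerate}
Conversely, all these subvarieties are periodic, and each leaf contains
only finitely many of them.
\end{theorem}

No genericity is assumed on the eigenvalues, and no inequality between
$n$ and $\dim V$. The components of the closure of an infinite orbit are
periodic and of positive dimension, so we obtain:

\begin{corollary}
The Zariski closure in $\cL$ of an infinite $P_n$-orbit is a finite union
of subvarieties listed in Theorem \ref{th:main}. If no three of the
$\lambda_i$ coincide, then every orbit is either finite or Zariski dense
in a union of connected components of $\cL$.
\end{corollary}

The exceptions can be small. For example, the transpositions $(12)$,
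$(12)$, $(12)$, $(23)$ define a triple cover of genus one, whose
two-parameter monomial family lies in a leaf of dimension six.

The proof begins with a device of Goldman \cite{Goldman_ergodic}. If
$\tr(r_1r_2)$ is not constant on $Z$, then the powers of $\sigma_1^2$
are dense in a twist flow, so $Z$ is invariant under this flow. We then
study the position of the other $r_k$ relative to the two non-constant
eigenlines of $r_1r_2$. If this position is always general, the twist
flows span the tangent space of the leaf or of its orthogonal locus. The
main work is in the opposite case. There, one special position forces
three of the pseudo-reflections to generate a dihedral group after a
middle convolution. A twist flow makes two of them equal, and we move
this pair around as in the classical argument of L\"uroth and Clebsch
for branched covers. This shows that the tuple is monomial. Finally, a
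chain of vanishing cycles on $C$ provides enough flows to fill $J$.

\section{Pseudo-reflections and Stokes matrices}\label{sc:review}

This section collects standard facts; see \cite{Boalch_Klein} and
\cite{DR}. The linear algebra is valid over any algebraically closed
field $K\supset\bC$.

Write $r_i=1-v_i\otimes\alpha_i$ with $v_i\in V$ and $\alpha_i\in V^*$,
so that $r_i^{-1}=1+\lambda_i^{-1}v_i\otimes\alpha_i$. Put
$$
 a_{ij}=\alpha_i(v_j),\qquad A=(a_{ij}),\qquad x_{ij}=a_{ij}a_{ji}.
$$
Then $a_{ii}=1-\lambda_i$, and
$\tr(r_ir_j)=\dim V-2+\lambda_i+\lambda_j+x_{ij}$ for $i\ne j$. The
matrix $A$ is defined up to conjugation by the diagonal torus $T$. We
draw an arrow $i\to j$ when $i\neq j$ and $a_{ij}\ne0$.

A tuple is irreducible if and only if the $v_i$ span $V$, the $\alpha_i$
span $V^*$, and this directed graph is strongly connected. In that case
it is recovered from $A$ on $V=K^n/\ker A$. Thus the irreducible tuples
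of all ranks with given $\lambda_i$ form the quotient $\cM$ of the set
of strongly connected matrices by $T$. Its points are separated by the
\emph{cycle products} $a_{i_1i_2}a_{i_2i_3}\cdots a_{i_si_1}$ with
$s\ge2$ distinct indices. Each leaf is embedded in $\cM$, since the
tuple depends algebraically on $A$ where the rank of $A$ is constant.

Write $A=U-L$, with $U$ upper unitriangular and $L$ lower triangular.
Up to normalization, $U$ and $L$ are the two Stokes matrices. The
\emph{middle convolution} \cite{Katz}, \cite{DR} takes the form
$$
 \MC_q(U-L)=U-qL .
$$
With $j=i+1$ and $k\ne i,j$, the braid $\sigma_i$ exchanges $\lambda_i$
and $\lambda_j$ and acts by
\begin{align*}
 a'_{ij}&=\lambda_i^{-1}a_{ji},&
 a'_{ik}&=a_{jk}+\lambda_i^{-1}a_{ji}a_{ik},&
 a'_{jk}&=a_{ik},\\
 a'_{ji}&=\lambda_ia_{ij},&
 a'_{ki}&=a_{kj}-a_{ij}a_{ki},&
 a'_{kj}&=a_{ki}.
\end{align*}
These formulas show that $\MC_q$ commutes with $B_n$. The product
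$r_1\cdots r_n$ is induced by $U^{-1}L$ on the quotient of $K^n$ by the
fixed space $\ker A$ of $U^{-1}L$, and the two Jordan forms determine
each other. Hence $\MC_q$ maps leaves isomorphically to leaves.

The \emph{dual} tuple, formed by the inverse transposes of the $r_i$,
gives another braid-equivariant map between leaves. It exchanges the
roles of the $v_i$ and the $\alpha_i$.

The following operations are realized by braids.
\begin{itemize}
\item[(M1)] One can \emph{slide} $r_k$ to the right or to the left,
leaving it unchanged and conjugating the members it passes by $r_k$ or
$r_k^{-1}$ respectively. If exactly one of $r_i$ and $r_j$ is passed,
then $a_{ij}$ becomes $a_{ij}+\varepsilon a_{ik}a_{kj}$ with
$\varepsilon\in\{-1,\lambda_k^{-1}\}$. If both or neither are passed,
then $a_{ij}$ is unchanged.
\item[(M2)] One can permute the tuple cyclically, by sliding $r_1$ to
the end. So slides may also be performed in the cyclic order.
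\item[(M3)] One can bring any subtuple unchanged to the first places,
and then permute it cyclically up to simultaneous conjugation of the
subtuple.
\end{itemize}

We will use the following theorem in Section \ref{sc:hamiltonian}. It is
due to Goldman \cite{Goldman_flows} for closed surfaces; see
\cite{GHJW}, \cite{AMM} and \cite{Boalch_qH} for surfaces with boundary
and for complex groups.

\begin{theorem}\label{th:goldman}
Each leaf is smooth and carries an algebraic symplectic form defined by
the trace pairing. These forms are preserved by braids and by duality.
Up to a constant rescaling of time, the Hamiltonian flow of
$\tr(r_1r_2)$ conjugates $r_1$ and $r_2$ by $\exp(s\,r_1r_2)$ and fixes
the other $r_k$.
\end{theorem}

\section{Twist flows}\label{sc:flows}

From now on, $Z$ is a periodic subvariety of positive dimension. By a
\emph{relation} we mean an equation $F(A)=0$, where $F$ is a polynomial
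with complex coefficients which is a weight vector for $T$. An
irreducible tuple over an algebraically closed field $K\supset\bC$ is
\emph{generic} if, for some $\beta\in B_n$, it satisfies exactly the
relations which hold on $\beta(Z)$. Braids preserve genericity. For a
generic tuple, the $\lambda_i$ and the eigenvalues of $r_1\cdots r_n$
lie in $\bC$.

\begin{definition}
Two cyclically consecutive members $(r_i,r_{i+1})$ of a generic tuple
form a \emph{moving pair} if $x_{i,i+1}\notin\bC$.
\end{definition}

\begin{lemma}\label{lm:exists}
Some generic tuple has a moving pair.
\end{lemma}

\begin{proof}
Since $\dim Z>0$, a generic tuple has a cycle product outside $\bC$.
Choose a valuation of $K$, trivial on $\bC$, which is negative on it.
Among all tuples in the braid orbit, take a cycle product $\Gamma$ of
negative valuation with the least length $s$. If $s=2$, we are done by
(M3).

Suppose $s\ge3$. Let $i\to k\to j$ be a part of the cycle, and consider
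the cycle of length $s-1$ obtained by omitting $k$. Slide $r_k$
cyclically until exactly one of $r_i$ and $r_j$ has been passed. By
(M1), the new product along the shorter cycle is a $\bC$-linear
combination of the old products along the walks obtained from it by
inserting detours through $k$. The term $\Gamma$, with one detour
between $i$ and $j$, has a non-zero coefficient. A term with no detour,
or with at least two, is a product of cycle products of length less than
$s$, so its valuation is non-negative. If $\Gamma'$ is another term with
one detour, then $\Gamma\Gamma'$ is the term with no detour times the
term with both detours, so $\Gamma'$ has positive valuation. Hence the
new cycle product has negative valuation, contrary to the choice of $s$.
\end{proof}

Let $(r_1,r_2)$ be a moving pair, and put $c=r_1r_2$. The $2\times2$
block of $A$ has non-constant determinant. So $V$ is the direct sum of
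the plane $\Pi=\langle v_1,v_2\rangle$ and
$\ker\alpha_1\cap\ker\alpha_2$, on which $r_1$ and $r_2$ act trivially.
We have
\begin{equation}\label{eq:c}
 cv_1=(\lambda_1+x_{12})v_1-a_{21}v_2,\qquad
 cv_2=\lambda_2(v_2-a_{12}v_1).
\end{equation}
The eigenvalues $\mu_\pm$ of $c$ on $\Pi$ are the roots of
\begin{equation}\label{eq:charpoly}
 \mu^2-(\lambda_1+\lambda_2+x_{12})\mu+\lambda_1\lambda_2 ,
\end{equation}
so none of $\mu_+$, $\mu_-$, $\mu_+/\mu_-$ lies in $\bC$. Let $P_\pm$ be
the corresponding spectral projections on $V$. They have rank one. By
(\ref{eq:c}) and its dual,
\begin{equation}\label{eq:nonzero}
 P_\pm v_i\ne0,\qquad \alpha_iP_\pm\ne0\qquad(i=1,2).
\end{equation}
The \emph{flow} of the pair is the family $\rho(t)$ obtained by
conjugating $r_1$ and $r_2$ by $1+(t-1)P_+$ and fixing the other $r_k$:
$$
 v_i(t)=(tP_++P_-)v_i,\qquad
 \alpha_i(t)=\alpha_i(t^{-1}P_++P_-)\qquad(i=1,2).
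$$
It fixes $c$. By (M2), all this applies to any moving pair.

\begin{lemma}\label{lm:flow}
Every relation satisfied by $\rho$ holds along the flow of a moving
pair. If $t$ is an indeterminate, then $\rho(t)$ is generic.
\end{lemma}

\begin{proof}
The braid $\sigma_1^2$ conjugates the pair by $c$, so
$\sigma_1^{2k}\rho=\rho((\mu_+/\mu_-)^k)$. Some power of $\sigma_1^2$
preserves $\beta(Z)$. A relation satisfied by $\rho$ therefore holds on
$\rho(t)$ for infinitely many $t$, and hence identically. Conversely, a
relation which holds identically holds at $t=1$.
\end{proof}

\section{Position relative to a moving pair}\label{sc:position}

Let $(r_1,r_2)$ be a moving pair in a generic tuple. For $k\ge3$, put
$$
 u_\pm(k)=P_\pm v_k,\qquad y_\pm(k)=\alpha_kP_\pm ,
$$
and $u=u_++u_-$, $y=y_++y_-$.

\begin{definition}
The index $k$, or the member $r_k$, is \emph{linked} to the pair if
$u_\pm(k)$ and $y_\pm(k)$ are all non-zero, and \emph{detached} if they
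are all zero. It is \emph{attached to} $P_+$ if $u_+(k)$ and $y_+(k)$
are non-zero while $u_-(k)$ and $y_-(k)$ are zero, and similarly for
$P_-$. It is \emph{crossed} if
$$
 P_+r_kP_-\ne0\quad\text{or}\quad P_-r_kP_+\ne0 .
$$
\end{definition}

Note that $P_\pm r_kP_\mp=-u_\pm(k)\otimes y_\mp(k)$. These properties
are unchanged when $r_k$ is conjugated by $c$. Hence the braid
\begin{equation}\label{eq:rotation}
 (r_1,r_2,r_3,\ldots,r_n)\longmapsto
 (r_1,r_2,r_4,\ldots,r_n,cr_3c^{-1})
\end{equation}
can be iterated to bring any $r_k$ to the third place without affecting
them. We refer to this as \emph{rotating}. It conjugates
$r_3,\ldots,r_{k-1}$ by $c$ and changes no other member.

\begin{lemma}\label{lm:crossed}
A crossed index is linked. If $r_3$ is linked, then $x_{23}$ is not
constant along the flow of $(r_1,r_2)$, the pair $(r_2,r_3)$ is moving,
and $r_1$ is linked to it.
\end{lemma}

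\begin{proof}
After rotating, we may consider the index $3$. Along the flow,
$$
 x_{23}(t)=\alpha_3\bigl((tP_++P_-)v_2\bigr)\,
           \alpha_2\bigl((t^{-1}P_++P_-)v_3\bigr).
$$
By (\ref{eq:nonzero}), this is non-constant exactly when $r_3$ is
crossed. Put
\begin{equation}\label{eq:delta}
 \Delta=\tr([r_1r_2,r_2]\,r_3)=-\tr(r_1\,[r_2r_3,r_2]).
\end{equation}
The first expression gives
$(\mu_+-\mu_-)\,t\,dx_{23}/dt=\Delta(\rho(t))$. So by Lemma
\ref{lm:flow}, $r_3$ is crossed exactly when $\Delta(\rho)\ne0$.

Assume this. Then $(r_2,r_3)$ is moving, again by Lemma \ref{lm:flow}.
The second expression in (\ref{eq:delta}) shows that $x_{12}$ is
non-constant along the flow of $(r_2,r_3)$, so $r_1$ is crossed for that
pair. If one of $u_\pm(3)$, $y_\pm(3)$ vanished, then $\mu_+$ or $\mu_-$
would be an eigenvalue of $r_1r_2r_3$. The vanishing of the resultant of
(\ref{eq:charpoly}) and the characteristic polynomial of $r_1r_2r_3$ is
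a relation. It would hold along the flow of $(r_2,r_3)$, which fixes
$r_1r_2r_3$. Then $x_{12}$ would take finitely many values along this
flow, a contradiction. This proves the first assertion. Applying it to
$(r_2,r_3)$ shows that $r_1$ is linked to that pair.
\end{proof}

\begin{lemma}\label{lm:noarrow}
If $y(l)=0$ and $k$ is linked, then $a_{lk}=0$.
\end{lemma}

\begin{proof}
Since $\alpha_lc=\alpha_l$, we may rotate so that $k=3$. The relation
$\alpha_l(v_2)=0$ holds along the flow of $(r_2,r_3)$, and the vectors
$v_2(t)$ span $\langle v_2,v_3\rangle$.
\end{proof}

\begin{lemma}\label{lm:shorten}
Let $l,l'\ge3$ be distinct indices joined by a directed path whose
interior vertices are detached. Then there is a generic tuple with the
same $r_1$, $r_2$ and an arrow whose source and target have the same
$u_\pm$ and $y_\pm$ as $l$ and $l'$ respectively.
\end{lemma}

\begin{proof}
Take a shortest such path $l=l_1\to\cdots\to l_s=l'$, and suppose
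$s\ge3$. Slide $r_{l_2}$ cyclically, and stop as soon as one of
$r_{l_1}$ and $r_{l_3}$ has been passed. Since $l_2$ is detached, this
changes neither the pair nor any $u_\pm$ or $y_\pm$. By (M1), the entry
$a_{l_1l_3}=0$ becomes non-zero. The entries $a_{l_jl_{j+1}}$ with
$j\ge3$ are unchanged, because $a_{l_2l_{j+1}}=0$. So the path becomes
shorter, and we conclude by induction.
\end{proof}

\begin{lemma}\label{lm:types}
Every index $k\ge3$ is linked, attached or detached.
\end{lemma}

\begin{proof}
An index which is not crossed and has $u\ne0$ and $y\ne0$ is attached.
By Lemma \ref{lm:crossed} and duality, it remains to exclude an index
$l$ with $y(l)=0$ and $u(l)\ne0$.

Take a path from $l$ to $1$, and let $l'$ be its first vertex with
$y(l')\ne0$. Replace $l$ by the last vertex before $l'$ with $u\ne0$.
The vertices between $l$ and $l'$ are now detached. By Lemma
\ref{lm:shorten} and a rotation, we may assume that $l=3$ and
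$\alpha_3(v_{l'})\ne0$. We also have $a_{23}\ne0$, since otherwise the
flow of $(r_1,r_2)$ would give $u(3)=0$.

Consider the generic tuple
$$
 (r_1r_3r_1^{-1},\,r_1,\,r_2',\,r_4,\ldots,r_n),\qquad
 r_2'=r_3^{-1}r_2r_3 .
$$
Since $\alpha_3$ vanishes on $\Pi$, the first member has covector
$\alpha_3$, and $r_2'$ has vector $v_2$ and covector
$\alpha_2-a_{23}\alpha_3$. Thus $(r_1,r_2')$ is a moving pair with the
same plane $\Pi$ and the same eigenlines in $\Pi$ as $(r_1,r_2)$. By
Lemma \ref{lm:noarrow}, $r_{l'}$ is linked to neither pair, so it is
crossed for neither.

Choose the signs so that $\alpha_{l'}$ is non-zero on $\im P_+$. Then
the projections of $v_{l'}$ to $\Pi$ defined by the two pairs both lie
in $\im P_+$. Their difference $d$ satisfies $\alpha_1(d)=0$ and
$\alpha_2(d)=a_{23}\alpha_3(v_{l'})\ne0$. This contradicts
$\alpha_1P_+\ne0$.
\end{proof}

\begin{lemma}\label{lm:both}
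Suppose that some index is not linked. If the tuple has a linked index,
then it has an attached index. In any case, some generic tuple with the
same $r_1$, $r_2$ has both a linked and an attached index.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:noarrow}, an arrow from a detached index ends at a
detached or attached index. The first assertion follows by strong
connectivity.

Now suppose that no index is linked. Let $I$ be the set of indices from
which a path in $\{3,\ldots,n\}$, possibly of length zero, leads to an
index attached to $P_+$. The subspace
$$
 W=\im P_++\langle v_k\mid k\in I\rangle
$$
is invariant under $r_3,\ldots,r_n$, and each $r_k$ acts on it with
determinant $1$ or $\lambda_k$. If no element of $I$ is attached to
$P_-$, then $W\subset\ker P_-$, so $c$ preserves $W$ with determinant
$\mu_+$. This is impossible, since the eigenvalues of $r_1\cdots r_n$
lie in $\bC$.

So there is a path from an index attached to $P_-$ to one attached to
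$P_+$, and a shortest one has detached interior. By Lemma
\ref{lm:shorten}, we may assume that it is an arrow $l\to l'$. Slide
$r_{l'}$ past $r_l$ within the places $3,\ldots,n$. The resulting
conjugate of $r_l$ has $u_-\ne0$ and $y_+\ne0$, so it is linked, while
$r_{l'}$ remains attached.
\end{proof}

\section{Monomial tuples and vanishing cycles}\label{sc:monomial}

In this section we assume that, in some generic tuple, some index is not
linked to a moving pair $(r_1,r_2)$. We show that case 3 of Theorem
\ref{th:main} holds.

Let $P$ and $P'$ be orthogonal idempotents of rank one. We say that a
pseudo-reflection $r=1-v\otimes\alpha$ \emph{exchanges} them if
$$
 r-1=(P+P')(r-1)(P+P')\quad\text{and}\quad rP=P'r .
$$
Given the first condition, the second is equivalent to
$\alpha(Pv)=\alpha(P'v)=1$. Any two pseudo-reflections exchanging $P$
and $P'$ are involutions, and are conjugate by $1+(t-1)P$ for some $t$.

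\begin{lemma}\label{lm:computation}
Suppose that $3$ is linked and $l$ is attached. Then
$\lambda_1=\lambda_2=\lambda_3$. With a suitable choice of signs, the
spectral projections $Q_\pm$ of the moving pair $(r_2,r_3)$ satisfy
\begin{equation}\label{eq:attached}
 \alpha_lQ_-=0,\qquad \alpha_lQ_+=\alpha_l(v_1)\,\alpha_1Q_+\ne0 .
\end{equation}
If $\lambda_1=-1$, then moreover
\begin{equation}\label{eq:ones}
 \alpha_i(Q_\pm v_i)=1\qquad(i=1,2,3).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{eq:nonzero}), $\alpha_l$ is non-zero on $v_1$ and on $v_2$.
Normalize $\alpha_l(v_1)=1$, and put $\eta=\alpha_l(v_2)$ and
$\zeta=a_{12}-\eta$. The restriction of $\alpha_l$ to $\Pi$ is an
eigencovector of $c$. By (\ref{eq:c}), this is the relation
\begin{equation}\label{eq:eigen}
 a_{21}\eta\zeta+\lambda_1\eta+\lambda_2\zeta=0 .
\end{equation}
In particular $\zeta\ne0$. Along the flow of $(r_2,r_3)$ we have
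$$
 a_{12}=b_+t+b_-,\qquad a_{21}=d_+t^{-1}+d_-,
$$
where $b_\pm=\alpha_1(Q_\pm v_2)$ and $d_\pm=\alpha_2(Q_\pm v_1)$ are
non-zero by Lemma \ref{lm:crossed}. Write also $\eta=\eta_+t+\eta_-$ and
$\zeta=\zeta_+t+\zeta_-$. The coefficients of $t^2$ and $t^{-1}$ in
(\ref{eq:eigen}) give $\eta_+\zeta_+=\eta_-\zeta_-=0$. After exchanging
the signs if necessary, we get $\eta=b_+t$ and $\zeta=b_-$. This proves
(\ref{eq:attached}), and (\ref{eq:eigen}) becomes
$$
 b_+d_+=-\lambda_2,\qquad b_-d_-=-\lambda_1 .
$$

Let $\nu_\pm$ be the eigenvalues of $r_2r_3$ on $\im Q_\pm$. Put
$s_\pm=\alpha_1(Q_\pm v_1)$ and $m_\pm=\alpha_2(Q_\pm v_2)$, so that
$b_\pm d_\pm=s_\pm m_\pm$. From $m_++m_-=1-\lambda_2$ and
$$
 \nu_+m_++\nu_-m_-=\alpha_2(r_2r_3v_2)
 =\lambda_2(1+\lambda_3-\nu_+-\nu_-)
$$
we obtain
\begin{equation}\label{eq:m}
 m_\pm=\frac{(1-\nu_\pm)(\lambda_2-\nu_\mp)}{\nu_\pm-\nu_\mp}.
\end{equation}
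Up to an additive constant, $\tr(r_1r_2r_3)$ equals
$\nu_++\nu_-+(1-\nu_+)s_++(1-\nu_-)s_-$. Since
$\nu_+\nu_-=\lambda_2\lambda_3$, this is $f(\nu_+)$, where
$$
 f(\nu)=\nu+\frac{\lambda_2\lambda_3}{\nu}
 -\frac{\nu^2-\lambda_2\lambda_3}{\nu-\lambda_3}
 -\lambda_1\frac{\nu^2-\lambda_2\lambda_3}{\nu(\nu-\lambda_2)} .
$$
If $f$ were non-constant, then $x_{23}$ would be algebraic over
$\bC(\tr(r_1r_2r_3))$. This is impossible by Lemma \ref{lm:flow}, because
the flow of $(r_1,r_2)$ fixes this trace and does not fix $x_{23}$. So
$f$ is constant. Its residue at $0$ is $\lambda_3(\lambda_2-\lambda_1)$,
and it has a pole at $\lambda_3$ if $\lambda_3\ne\lambda_2$. Hence
$\lambda_1=\lambda_2=\lambda_3$.

If the common value is $-1$, then (\ref{eq:m}) gives $m_\pm=1$, and so
$s_\pm=1$. Thus $r_2$ exchanges $Q_+$ and $Q_-$, and so does
$r_3=r_2^{-1}(r_2r_3)$. This proves (\ref{eq:ones}).
\end{proof}

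By Lemmas \ref{lm:both} and \ref{lm:computation}, $\lambda_1=\lambda_2$,
and this value occurs at least three times. By Lemma \ref{lm:types}, an
index $k$ fails to be linked exactly when $\alpha_k$ kills an
eigenvector of $c$ in $\Pi$. This condition is preserved by $\MC_q$,
which multiplies both the matrix of (\ref{eq:c}) and the row
$(a_{k1},a_{k2})$ by $q$. So we may replace $Z$ by
$\MC_{-1/\lambda_1}(Z)$ and assume for the rest of the section that
$$
 \lambda_1=\lambda_2=-1 .
$$

\begin{lemma}\label{lm:exchange}
If a generic tuple has an index which is not linked to $(r_1,r_2)$, then
every linked member exchanges $P_+$ and $P_-$.
\end{lemma}

\begin{proof}
We may assume that there is a linked index, and hence an attached one.
In the cyclic order on $\{3,\ldots,n\}$, choose an attached index which
is followed by a linked one, with only detached indices in between.
After rotating, $3$ is linked and some attached index $l$ is larger than
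all linked indices. Put
$$
 w=(1-Q_+-Q_-)v_1\in\langle v_1,v_2,v_3\rangle .
$$
We claim that $\alpha_j(w)=0$ for all $j$. This is clear for $j=2,3$,
and follows from (\ref{eq:ones}) for $j=1$. For attached $j$ it follows
from (\ref{eq:attached}) and (\ref{eq:ones}), and for detached $j$ from
Lemma \ref{lm:noarrow}.

For the linked indices, put $\gamma_i=\alpha_i-\alpha_l/\alpha_l(v_i)$.
By (\ref{eq:attached}) and (\ref{eq:ones}), for $i=1,3$ the denominator
is non-zero and $\gamma_iQ_+=0$. Since $\gamma_i(w)=0$, the restrictions
of $\gamma_1$ and $\gamma_3$ to $\langle v_1,v_2,v_3\rangle$ factor
through $Q_-$, so they are proportional. As $\gamma_1(v_1)=1$, we obtain
\begin{equation}\label{eq:gamma}
 \gamma_j(v_2)=\gamma_j(v_1)\,\gamma_1(v_2)
\end{equation}
for $j=3$. The same holds for every linked $j$, since $r_j$ can be
rotated to the third place without changing $r_l$. Let $j>3$ be linked.
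The covector $\gamma_j-\gamma_j(v_1)\gamma_1$ kills $v_1$ and is not
affected by the flow of $(r_2,r_3)$. By (\ref{eq:gamma}) and Lemma
\ref{lm:flow}, it kills every $v_2(t)$, and hence $w$. Therefore
$\alpha_j(w)=0$, as claimed.

It follows that $w=0$, so $v_3\in\Pi$. Let $j>3$ be linked, and rotate
$r_j$ to the third place. The vector $v_3$ is replaced by $cv_3\in\Pi$.
It is not proportional to $v_1$, since that relation would fail along
the flow of $(r_1,r_2)$. The linear dependence of $v_1$, $v_2$ and
$cv_3$ persists along the flow of $(r_2,r_j)$, so
$v_j\in\langle v_1,cv_3\rangle=\Pi$. Dually,
$\alpha_j\in\langle\alpha_1,\alpha_2\rangle$ for all linked $j$.

Finally, with any linked $r_j$ in the third place, (\ref{eq:ones}) shows
that $r_1$, $r_2$ and $r_j$ all exchange $Q_+$ and $Q_-$. So $c$
commutes with $Q_\pm$, and $\{Q_+,Q_-\}=\{P_+,P_-\}$.
\end{proof}

\begin{proposition}\label{pr:monomial}
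Some generic tuple is monomial, that is, it permutes the summands of a
decomposition of $V$ into lines.
\end{proposition}

\begin{proof}
Take a generic tuple in which $3$ is linked and some other index is not.

\emph{Step 1.} Call $\sigma_3,\ldots,\sigma_{n-1}$, the rotation
(\ref{eq:rotation}) and their inverses the \emph{outer moves}. They
preserve the existence of an index which is not linked. This is clear
for the rotation. The move $\sigma_i^{\pm1}$ conjugates one member by
another one, which it leaves unchanged. If the latter is linked, it
exchanges $P_+$ and $P_-$ by Lemma \ref{lm:exchange}, so conjugation by
it preserves the property of being linked. Consequently, after any
sequence of outer moves, each member $r$ in the places $3,\ldots,n$
satisfies
\begin{equation}\label{eq:star}
 P_+rP_-=P_-rP_+=0,\quad\text{or}\quad
 r\text{ exchanges }P_+\text{ and }P_- .
\end{equation}

Apply this to the generic tuple $\rho(t)$ given by the flow of
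$(r_2,r_3)$. Since $r_1$, $r_2(t)$ and $r_3(t)$ all exchange $P_+$ and
$P_-$, the spectral projections of $r_1r_2(t)$ do not depend on $t$. The
condition (\ref{eq:star}) is closed, so it also holds after any outer
moves at the value $t_0$ for which $r_2(t_0)=r_1$. There $c=1$, and
(\ref{eq:rotation}) is a cyclic permutation of
$(r_3(t_0),r_4,\ldots,r_n)$. Together with slides, it allows us to
conjugate this whole subtuple by any of its members or their inverses.

Let $H$ be the group generated by $r_3(t_0),r_4,\ldots,r_n$, and let $R$
be the set of $H$-conjugates of these generators. We have shown that
every $r\in R$ satisfies (\ref{eq:star}). The same is then true with
$\{P_+,P_-\}$ replaced by any $H$-conjugate. The algebra generated by
$H$ and $P_\pm$ contains the original tuple, so it acts irreducibly.

\emph{Step 2.} Let $B\supset\{P_+,P_-\}$ be a maximal set of mutually
orthogonal idempotents, every two-element subset of which is an
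$H$-conjugate of $\{P_+,P_-\}$. Let $E$ be their sum. Call
$r=1-v\otimes\alpha\in R$ \emph{inner} if $Ev=v$, $\alpha E=\alpha$, and
conjugation by $r$ permutes $B$. We claim that $r$ is inner whenever
$Ev\ne0$ and $\alpha E\ne0$.

If $Pv\ne0$ and $\alpha P'\ne0$ for distinct $P,P'\in B$, then $r$
exchanges them by (\ref{eq:star}). Otherwise there is $P\in B$ with
$Pv\ne0$ and $\alpha P\ne0$, while $P'r=P'=rP'$ for all other $P'\in B$.
Fix such a $P'$, let $s\in R$ exchange $P$ and $P'$, and put
$P''=rPr^{-1}$. The idempotent $P''$ is orthogonal to $B\setminus\{P\}$,
and $\{P'',P'\}$ is conjugate to $\{P,P'\}$. Apply (\ref{eq:star}) to
$s$ and $\{P'',P'\}$. If $P''sP'=P'sP''=0$, then $P''$ is orthogonal to
$P$ as well and commutes with $s$. So $\{P'',P\}$ is conjugate to
$\{P'',P'\}$, and $B\cup\{P''\}$ contradicts maximality. Hence $s$
exchanges $P''$ and $P'$, which means that $P''=P$. Then $r$ commutes
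with $P$, so $Pv=v$ and $\alpha P=\alpha$. This proves the claim.

\emph{Step 3.} Let $W\subset\ker E$ be the span of the vectors $v'$ of
those $r'=1-v'\otimes\alpha'\in R$ with $Ev'=0$ and $\alpha'E\ne0$. We
show that $rv'\in W$ for each such $r'$ and each
$r=1-v\otimes\alpha\in R$. We may assume that $\alpha(v')\ne0$, so that
$r$ is not inner. Suppose that $Ev\ne0$. Then $\alpha E=0$ by Step 2,
and the vector and covector of $r'rr'^{-1}$ satisfy
$$
 Er'v=Ev\ne0,\qquad
 \alpha r'^{-1}E=(\det r')^{-1}\alpha(v')\,\alpha'E\ne0 .
$$
So $r'rr'^{-1}$ is inner, and its covector kills $v'$. But
$\alpha(r'^{-1}v')=(\det r')^{-1}\alpha(v')\ne0$. Hence $Ev=0$. If
$\alpha E\ne0$, then $v\in W$. If $\alpha E=0$, then $rr'r^{-1}$ is one
of the elements defining $W$. In both cases $rv'\in W$.

By irreducibility, $W=0$. So every $r\in R$ is inner or has
$\alpha E=0$, and $\im E$ is invariant. Therefore $E=1$, all elements of
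$R$ are inner, and the tuple permutes the lines $\im P$ with $P\in B$.
\end{proof}

\begin{proposition}\label{pr:family}
$Z$ is a monomial family of genus $g\ge1$.
\end{proposition}

\begin{proof}
Put $m=\dim V$. A monomial pseudo-reflection either scales one line, or
is an involution exchanging two lines. By irreducibility, the
transpositions of the tuple in Proposition \ref{pr:monomial} generate
$S_m$. They define a connected cover $C$ as in Definition
\ref{def:monomial}, of some genus $g$, and the tuple is the direct image
of a rank one local system. Its monodromies at the poles are powers of
eigenvalues of $r_1\cdots r_n$, so they lie in $\bC$. Thus the tuple is
a $K$-point of a torsor $J$ defined over $\bC$. Since $\dim Z>0$, it is
not a $\bC$-point, and $g\ge1$.

By a theorem of Kluitmann \cite{Kluitmann}, the braid group acts
transitively on the tuples of transpositions which generate $S_m$ and
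have a given length and a given product. If the product has $e$ cycles,
our tuple of transpositions has length $m+e-2+2g$. There is a generating
factorization of length $m+e-2$: factor each cycle minimally, and join
the cycles by $e-1$ pairs of equal transpositions. Repeating its first
factor $2g+1$ times gives one of our length. So after a braid we may
assume that, for two basis vectors $e_a$ and $e_b$,
$$
 r_ie_a=z_ie_b,\qquad r_ie_b=z_i^{-1}e_a\qquad(i=1,\ldots,2g+1).
$$
Over a disk containing these $2g+1$ branch points, the two sheets form a
surface of genus $g$ with one boundary circle. The vanishing cycles over
the arcs joining consecutive branch points are therefore a basis of
$H_1(C;\bZ)$. The holonomies $h_i=z_i/z_{i+1}$, $i=1,\ldots,2g$, along
them are coordinates on $J$.

Some $h_i$ is not in $\bC$. Since $x_{i,i+1}=2+h_i+h_i^{-1}$, the pair
$(r_i,r_{i+1})$ is moving. Its flow multiplies $z_i$ and $z_{i+1}$ by an
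indeterminate $t_i$, after which the neighboring pairs in the chain are
moving. Continuing outwards with new indeterminates, we reach a generic
tuple with coordinates
$$
 h_j\,t_{j-1}/t_{j+1}\qquad(j=1,\ldots,2g),
$$
where $t_0=t_{2g+1}=1$. These are algebraically independent. So this
tuple is a generic point of $J$, and a braid translate of $Z$ is a
monomial family. Braids carry monomial families to monomial families.
\end{proof}

\section{Hamiltonian vector fields}\label{sc:hamiltonian}

It remains to treat the case where, in every generic tuple, every moving
pair is linked to all other members. By Lemmas \ref{lm:exists} and
\ref{lm:crossed}, there is a generic tuple in which all consecutive
pairs are moving. The braid $\sigma_i^{\pm1}$ preserves $x_{i,i+1}$, so
by Lemma \ref{lm:crossed} the same is true for all its braid translates.
By (M3), it follows that no $x_{ij}$ is constant on $Z$.

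By Lemma \ref{lm:flow} and Theorem \ref{th:goldman}, the Hamiltonian
vector fields of the functions $x_{12}\circ\beta$, $\beta\in B_n$, are
tangent to $Z$. Take a general point $p\in Z$, so that $Z$ is smooth at
$p$ and $a_{ij}\ne0$ for all $i\ne j$. Let $D\subset T_p^*\cL$ be the
span of the differentials of these functions. It contains all the
$dx_{ij}$.

For distinct $i,j,k$, put
$$
 \tau_+=a_{ij}a_{jk}a_{ki},\qquad \tau_-=a_{ji}a_{ik}a_{kj},\qquad
 \omega_{ijk}=\tau_+/\tau_- .
$$
Triangles generate the cycles of the complete graph, so the $dx_{ij}$
and $d\omega_{ijk}$ span $T_p^*\cM$, and hence $T_p^*\cL$. For $i<j<k$,
the function $x$ of the pair $(r_ir_jr_i^{-1},r_k)$ is one of the
$x_{12}\circ\beta$, and it equals
$$
 (a_{jk}+\lambda_i^{-1}a_{ji}a_{ik})(a_{kj}-a_{ij}a_{ki})
 =x_{jk}-\lambda_i^{-1}x_{ij}x_{ik}-\tau_++\lambda_i^{-1}\tau_- .
$$
Permuting the triple cyclically by (M3), we obtain
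\begin{equation}\label{eq:tau}
 d\tau_+-\lambda^{-1}d\tau_-\in D\qquad
 \text{for }\lambda=\lambda_i,\lambda_j,\lambda_k .
\end{equation}

Suppose first that the $\lambda_i$ are not all equal. By (\ref{eq:tau}),
$d\omega_{ijk}\in D$ unless $\lambda_i=\lambda_j=\lambda_k$. In the
latter case, choose $l$ with $\lambda_l\ne\lambda_i$ and use
$\omega_{ijk}=\omega_{ijl}\omega_{jkl}\omega_{kil}$. Thus $D=T_p^*\cL$.
The Hamiltonian vector fields then span $T_p\cL$, and $Z$ is a component
of $\cL$.

Suppose next that the $\lambda_i$ are all equal. After a middle
convolution, which preserves the assumption of this section as we saw in
Section \ref{sc:monomial}, we may assume that they equal $-1$. Then $D$
contains the differentials of $\tau_++\tau_-$ and of
$\tau_+\tau_-=x_{ij}x_{jk}x_{ik}$. So it contains $d\omega_{ijk}$ if
$\omega_{ijk}(p)\ne1$. If no $\omega_{ijk}$ is identically $1$ on $Z$,
then $Z$ is again a component of $\cL$.

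Otherwise all the $\omega_{ijk}$ are identically $1$ on $Z$. This needs
proof only for $n\ge4$. Suppose that $\omega_{123}=1$ for a generic
tuple. The involutions $r_3$ and $r_4$ conjugate $r_3r_4$ to its
inverse, so both exchange its two spectral projections. Hence
$r_3(t_0)=r_4$ at some time $t_0$ of the flow of $(r_3,r_4)$, and Lemma
\ref{lm:flow} gives $\omega_{124}=1$. By (M3), the equality $\omega=1$
therefore passes from one triple to all triples in any set of four
indices containing it, and hence to all triples.

In this case $A$ and its transpose have the same cycle products, so $Z$
is fixed pointwise by duality. A self-dual irreducible tuple containing
an element of determinant $-1$ is orthogonal, so the fixed locus $\cL^o$
of duality is the orthogonal locus. Since duality is a symplectic
involution of $\cL$, the locus $\cL^o$ is smooth and symplectic. The
functions $x_{ij}$ are invariant under duality, so their Hamiltonian
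vector fields restrict to those of $x_{ij}|_{\cL^o}$. Since
$\omega_{ijk}=1$ on $\cL^o$ near $p$, the $dx_{ij}$ span $T_p^*\cL^o$.
Hence $T_pZ=T_p\cL^o$, and $Z$ is a component of $\cL^o$.

For the converse, a leaf and its orthogonal locus have finitely many
components. In case 3 there are finitely many choices for $\lambda$, for
the cover with its marked points, and for the local monodromies, which
at the poles are powers of the eigenvalues at infinity. So each leaf
contains finitely many subvarieties from the list. The group $P_n$
permutes them, so they are periodic. This completes the proof of Theorem
\ref{th:main}.

\end{document}
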